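\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\s}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\oH}{\overline H}
\newcommand{\oA}{\overline A}
\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lin}{\operatorname{lin}}
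\newcommand{\edim}{\operatorname{edim}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title[Cohen--Macaulay type and blowing up]{Cohen--Macaulay representation type and the blow-up of the maximal ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We distinguish maximal Cohen--Macaulay modules over a local ring by a functor from the stable category to modules on the blow-up of the maximal ideal. We prove the second Brauer--Thrall conjecture for all Cohen--Macaulay local rings of dimension at least two, with infinite residue field, which are not of minimal multiplicity. It follows that a Gorenstein local ring of countable Cohen--Macaulay type with uncountable residue field is a hypersurface. We then show that, over $\mathbb C$, a complete Cohen--Macaulay isolated singularity of finite or countable type and of dimension at least four is a simple hypersurface singularity. This answers a question of Huneke and Leuschke in these dimensions.
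\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and Preliminaries}

A Cohen--Macaulay local ring has {\it finite} (resp.\ {\it countable}) {\it CM type} if it has finitely (resp.\ at most countably) many indecomposable maximal Cohen--Macaulay (MCM) modules up to isomorphism. Herzog \cite{He} proved that a Gorenstein ring of finite CM type is a hypersurface. The hypersurfaces of finite and of countable type were determined in \cite{Kn,BGS}. Outside the Gorenstein case there are the two three-dimensional examples of Auslander and Reiten \cite{AR}, and the standard graded rings of finite type were classified by Eisenbud and Herzog \cite{EHe}.

These results led to the following problems, for which we refer to \cite{Sc,HL,LW,St}. When countable type is concerned, the residue field is taken to be uncountable.
\begin{itemize}
\item[(a)] Does a ring of finite CM type and of dimension at least two have minimal multiplicity?
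\item[(b)] Is a ring of finite CM type and of dimension at least four a hypersurface?
\item[(c)] Is a Gorenstein ring of countable CM type a hypersurface?
\item[(d)] (Huneke--Leuschke) Does an isolated singularity of countable CM type have finite CM type?
\item[(e)] (Second Brauer--Thrall conjecture) For an isolated singularity of infinite CM type with infinite residue field, are there infinitely many multiplicities, each attained by infinitely many indecomposable MCM modules?
\end{itemize}
Dieterich \cite{Di} settled (e) for hypersurfaces over algebraically closed fields of characteristic not two. For standard graded rings, Stone \cite{St} studied countable type, and Faenzi and Pons-Llopis \cite{FP} determined the representation type in the reduced case. The work \cite{FP} is the closest to ours, and the idea of taking syzygies of Ulrich modules on linear sections comes from there. Its proof that these syzygies remain distinct depends on the grading. We know of no earlier solution of (a)--(e) for general local rings of higher dimension.

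Our replacement for the grading resembles the treatment of hearts by Liu and Nakaoka \cite{LN}. They compose the syzygy functor with a cohomological functor which kills projectives and takes values in an abelian category, and they show that this composite loses no information on the coheart. We form a similar composite. For our abelian category we take, in place of a heart, the modules over a chart of the blow-up. What the composite retains is then measured by a conductor ideal.

In section \ref{Section_Syzygy} we construct the functor and make this computation (Proposition \ref{PropKey}). It yields the conclusion of (e) for every Cohen--Macaulay local ring of dimension at least two, with infinite residue field, which is not of minimal multiplicity (Theorem \ref{ThmBT}). Neither completeness nor an isolated singularity is required.

In section \ref{Section_Sparse} we answer (a) and (c) affirmatively (Corollaries \ref{CorMin} and \ref{CorGor}). We also show that having few MCM modules is inherited by the local rings of the blow-up (Theorem \ref{ThmBlowup}).

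In section \ref{Section_High} we iterate the blow-up. This answers (b) affirmatively for excellent rings with perfect residue field (Corollary \ref{CorHigh}). For complete rings over $\mathbb C$, it proves (d) and (e) in dimension at least four, and classifies all rings of countable type in dimension at least five (Corollary \ref{CorC}). We do not settle (d) and (e) for non-Gorenstein rings of minimal multiplicity in dimension three.

\bigskip

We now fix the notation. The ring $(R,\m,k)$ is always Cohen--Macaulay local, of dimension $d$, and we put $c=d-1$. We write $e(X)$ for the multiplicity of a finitely generated module $X$, $\mu(X)$ for its number of generators, and $\Omega^iX$ for its $i$-th syzygy. Every MCM module satisfies $\mu(X)\le e(X)\le e(R)\mu(X)$. The category of MCM modules which are locally free on the punctured spectrum is denoted by $\CM_0(R)$.

\begin{defn}
We call $R$ a {\it hypersurface} if $\edim R\le d+1$. We say that $R$ has {\it minimal multiplicity} if Abhyankar's inequality $e(R)\ge\edim R-d+1$ is an equality.
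\end{defn}

\begin{fact}[{\rm cf.} \cite{Sa}]\label{FactMin}
Let $k$ be infinite, and let $(x_1,\dots,x_d)$ be a minimal reduction of $\m$. Then $R$ has minimal multiplicity if and only if $\m^2\subseteq(x_1,\dots,x_d)$. In this case the following hold for $e=e(R)$.
\begin{enumerate}
\item $G=\gr_\m R$ is Cohen--Macaulay, with Hilbert series $(1+(e-1)z)/(1-z)^d$. Hence $G$ is Koszul and has regularity at most one.
\item $R$ is Gorenstein if and only if $e\le2$, if and only if $R$ is a hypersurface.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Proposition 2.2]{Ta}}]\label{FactSplit}
Let $N\in\CM_0(R)$. If $f_1,\dots,f_s$ is a regular sequence in a sufficiently high power of $\m$, then $N$ is a direct summand of $\Omega^s(N/(f_1,\dots,f_s)N)$, up to free summands.
\end{fact}

\begin{fact}[{\cite[Proposition 1.5]{HI}}]\label{FactLin}
Let $F$ be the minimal free resolution of a finitely generated module $M$. Let $\lin F$ be the complex over $\gr_\m R$ obtained by reading the entries of its differentials modulo $\m^2$. If $\gr_\m M$ has a linear resolution, then $\lin F$ is a resolution of $\gr_\m M$.
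\end{fact}

\begin{fact}[\cite{EGHP,EHa}]\label{FactSmall}
The following hold over an algebraically closed field.
\begin{enumerate}
\item Let $E\subseteq\PP^r$ be a $2$-regular scheme. Then the components of $E_{\rm red}$ are varieties of minimal degree in their spans, and can be ordered so that each meets the union of the preceding ones in a linear space. In particular, any two of them meet in a linear space, possibly empty.
\item A variety of minimal degree is a linear space, a smooth quadric, a smooth rational normal scroll, the Veronese surface, or a cone over one of these.
\end{enumerate}
\end{fact}

\section{Syzygies of modules on the blow-up}\label{Section_Syzygy}

In this section $d\ge2$ and $k$ is infinite. Fix a minimal reduction $(x_1,\dots,x_d)$ of $\m$, and $r\ge1$ with $\m^{r+1}=(x_1,\dots,x_d)\m^r$. Put
\[ x=x_1,\qquad A=R[\m/x]\subseteq R_x,\qquad \oA=A/xA,\qquad u_i=x_i/x\in A. \]
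Since $\m A=xA$, the ring $\oA$ is a finitely generated $k$-algebra.

\subsection{The functor on the stable category}

\begin{defn}\label{DefH}
For a finitely generated $R$-module $X$, put $X^*=\Hom_R(X,R)$ and
\[ H(X)=\Hom_R(X,A)/AX^*,\qquad \oH(X)=xH(X)/x^2H(X). \]
\end{defn}

Thus $H=\uHom_R(-,A)$ is a contravariant $R$-linear functor from the stable category of $R$ to $A$-modules. It is half exact on those short exact sequences which remain exact under $(-)^*$, and so is cohomological in the sense of \cite{LN} for this exact structure. The functor $\oH$ is additive, with values in $\oA$-modules. It gives a lower bound for the size of $X$.

\begin{lem}\label{LemBound}
For any $b\ge1$, there is $j\ge1$ with the following property. If $\mu(X)\le b$ and $a\in k$, then any element of $\oH(X)$ killed by a power of $u_2-a$ is killed by $(u_2-a)^j$.
\end{lem}
\begin{proof}
We may assume that $X$ has no free summand. Evaluation at $b$ generators embeds $Z=\Hom_R(X,A)$ in $A^b$, and $X^*$ in $\m^{\oplus b}$. The element $x$ is regular on $A^b/Z$, so $W=x^{-1}AX^*$ is a submodule of $Z$ and $Z\cap xA^b=xZ$. Since $H(X)=Z/xW$, we obtain
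\[ \oH(X)\cong Z/(xZ+W)\subseteq A^b/(xA^b+W). \]
The last module is the quotient of $\oA^b$ by vectors with entries in the image of $x^{-1}\m$, which is a fixed finite-dimensional subspace of $\oA$. It therefore has a presentation matrix of fixed size with entries in this subspace.

Let $D$ be the polynomial ring over $k$ whose variables are the coefficients of such a matrix, together with $a$. We have a universal finitely generated $\oA\otimes_kD$-module $P$, and the element $w=u_2-a$. It suffices to find $j$ such that $w$ is injective on $w^jP_\tau$ for the fibre $P_\tau$ at every $k$-point $\tau$ of $\Spec D$.

By noetherian induction, we may replace $D$ by a quotient domain and need only treat a nonempty open subset of $\Spec D$. Choose $j$ such that $w$ is injective on $w^jP$. By generic freeness, we may assume that $P/w^jP$ and $w^jP/w^{j+1}P$ are free over $D$. Then both $w^jP\hookrightarrow P$ and $w\colon w^jP\to w^jP$ remain injective on each fibre, as required.
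\end{proof}

\begin{defn}\label{DefTilde}
Let $(F,\partial)$ be a complex of finite free $R$-modules with $\partial F\subseteq\m F$. We define a complex of free $A$-modules by
\[ \wt F=(F\otimes_RA,\ \partial/x). \]
For a module $X$ with minimal presentation $\partial\colon F_1\to F_0$, we put $\wt X=\Cok(\partial/x)$.
\end{defn}

A chain map $\iota$ between such complexes induces a chain map $\wt\iota=\iota\otimes A$, because $x$ is regular on $A$. The module $\wt X$ is determined by $X$ up to isomorphism, and its formation commutes with finite direct sums.

\subsection{Modules on thickened curves}

\begin{defn}
The sequence $x_1,\dots,x_d$ is {\it admissible} if, for $2\le i\le d$, the element $u_i$ is a non-zero-divisor on both $A/(u_{i+1},\dots,u_d)$ and $\oA/(u_{i+1},\dots,u_d)$.
\end{defn}

A prime of $A$ contains $u_i-a$, with $a\in R$, for at most one residue class of $a$. Hence we obtain an admissible sequence if we replace $x_i$ by $x_i-a_ix$ for $i=d,\dots,2$ in turn, avoiding finitely many residue classes of $a_i$ at each step. This changes neither $A$ nor $r$.

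Assume that the sequence is admissible, and fix $n\ge1$. Put $R_n=R[t]/(t^n)$, $A_n=A[t]/(t^n)$ and
\begin{align*}
C&=R_n/(x_2-tx,x_3,\dots,x_d),\\
M&=A_n/(u_2-t,u_3,\dots,u_d)=A/(u_2^n,u_3,\dots,u_d).
\end{align*}
We write $C_1$ and $M_1$ for these rings when $n=1$.

\begin{lem}\label{LemCurve}
The following holds.
\begin{enumerate}
\item $x$ is regular on $M$, and $x^rM\subseteq C\subseteq M$.
\item $X=\Omega_R^cM$ belongs to $\CM_0(R)$, and $\mu(X)\le n\,e(R)\dim_k\Tor^R_c(k,k)$.
\item Let $\cc$ be the largest ideal of $M$ contained in $C$. If $t^{n-1}x\in\cc$, then $R$ has minimal multiplicity.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $x$ is regular on a ring $B$ and $u$ is regular on $B/xB$, then $x$ is regular on $B/uB$. Thus admissibility shows that $x$ is regular on $M_1$. It also gives $t^iM/t^{i+1}M\cong M_1$ for $i<n$, so $x$ is regular on $M$.

The elements $x,x_2-tx,x_3,\dots,x_d$ form a system of parameters of the Cohen--Macaulay ring $R_n$. So $x$ is regular on $C$, and $C_x=M_x$ gives $C\subseteq M$. Since $\m^{r+1}C=x\m^rC$, we have $M=\bigcup_ix^{-i}\m^iC=x^{-r}\m^rC$.

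(2) By (1), $M$ is a finitely generated $R$-module of depth one, so $X$ is MCM. The module $M/C$ has finite length, and $C$ has finite projective dimension over $R$. Hence $X$ is locally free on the punctured spectrum. The $k$-vector space $M/xM$ has the same length as $C/xC$, which is $n\,e(R)$. The bound follows because $\Tor^R_c(M,k)\to\Tor^R_c(M/xM,k)$ is injective.

(3) The inclusion $C_1\subseteq M_1$ shows $t^iC\cap t^{i+1}M=t^{i+1}C$, and so $C\cap t^iM=t^iC$ for all $i$. If $t^{n-1}xM\subseteq C$, then $t^{n-1}xM\subseteq t^{n-1}C$, which means $xM_1\subseteq C_1$. Therefore $\m^2C_1\subseteq x^2M_1\subseteq xC_1$, that is, $\m^2\subseteq(x_1,\dots,x_d)$.
\end{proof}

\begin{prop}\label{PropKey}
For $X=\Omega^c_RM$, the following holds.
\begin{enumerate}
\item $u_2^n\,xH(X)=0$.
\item There is a surjection of $A$-modules $H(X)\to M/\cc$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Apply the $R$-linear functor $H\circ\Omega^c$ to the endomorphism $t$ of $M$. We obtain an $A$-linear endomorphism $T$ of $H(X)$ with $T^n=0$ and $xT=x_2=xu_2$. Thus $u_2$ agrees with $T$ on $xH(X)$.

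(2) Let $F$ be the minimal free resolution of $M$ over $R$. Let $K$ be the Koszul complex of $x_2-tx,x_3,\dots,x_d$ on $R_n$. It is an $R$-free resolution of $C$ of length $c$, with $\partial K\subseteq\m K$. The complex $\wt K$ is the Koszul complex of $u_2-t,u_3,\dots,u_d$ on $A_n$. Since the sequence is admissible and $t$ is nilpotent, $\wt K$ is an $A$-free resolution of $M$.

Lift $C\subseteq M$ to a chain map $\iota\colon K\to F$. The $A$-linear extension $\wt F_0\to M$ of the augmentation vanishes on the image of $\partial_1/x$, because $x$ is regular on $M$. The terms of $\wt F$ are projective and $\wt K$ is a resolution, so there is a chain map $\psi\colon\wt F\to\wt K$ over the identity of $M$. This step does not require $\wt F$ to be exact. The composite $\psi\wt\iota$ lifts the identity of $M$, and is therefore homotopic to the identity. Hence
\begin{equation}\label{EqOnto}
\wt\iota^{\,*}\colon \mathrm H^c(\Hom_A(\wt F,A))\to \mathrm H^c(\Hom_A(\wt K,A))
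\end{equation}
is surjective.

The coefficient of $t^{n-1}$ defines isomorphisms $R_n\cong\Hom_R(R_n,R)$ and $A_n\cong\Hom_A(A_n,A)$. They identify $\Ext^c_R(C,R)$ with $C$, and the target of (\ref{EqOnto}) with $M$. The $c$-cocycles of $\Hom_A(\wt F,A)$ are the $R$-linear maps $F_c\to A$ vanishing on the image of $\partial_{c+1}$. Thus (\ref{EqOnto}) gives an $A$-linear surjection
\[ \theta\colon\Hom_R(X,A)\to M, \]
whose restriction to $X^*$ is the composite
\[ X^*\twoheadrightarrow\Ext^c_R(M,R)\overset{\rho}{\longrightarrow}\Ext^c_R(C,R)=C\subseteq M. \]

The action of $A$ on $M$ makes $\Ext^c_R(M,R)$ an $A$-module. For $a\in A$, choose $i$ with $x^ia\in R$. Then $x^i\rho(a\xi)=x^ia\rho(\xi)$ for every $\xi$, and hence $\rho(a\xi)=a\rho(\xi)$ in $M$. So $\theta(X^*)$ is an ideal of $M$ contained in $C$. It follows that $\theta(AX^*)\subseteq\cc$, and $\theta$ induces the required surjection.
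\end{proof}

\subsection{The type is strongly unbounded}

\begin{thm}\label{ThmBT}
Let $d\ge2$ and let $k$ be infinite. If $R$ is not of minimal multiplicity, then for infinitely many integers $m$ the category $\CM_0(R)$ contains $|k|$ pairwise non-isomorphic indecomposable modules of multiplicity $m$.
\end{thm}
\begin{proof}
Start with an admissible sequence. Given $b$, take $j$ as in Lemma \ref{LemBound}, and put $n=jr+1$. For all but finitely many $a\in k$, the sequence stays admissible when $x_2$ is replaced by $x_2-a'x$, where $a'\in R$ lifts $a$. Let $X_a=\Omega^cM$ be the module attached to this sequence and to $n$.

By Proposition \ref{PropKey} (1), $\oH(X_a)$ is killed by $(u_2-a)^n$. Suppose that it is killed by $(u_2-a)^j$. Then $(u_2-a')^jxH(X_a)\subseteq x^2H(X_a)$, and by iteration
\[ (u_2-a')^{jr}xH(X_a)\subseteq x^{r+1}H(X_a). \]
Since $x^r\in\cc$, Proposition \ref{PropKey} (2) gives $t^{n-1}x\in\cc$. This contradicts Lemma \ref{LemCurve} (3).

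Therefore $X_a$ has an indecomposable summand $X'_a$ such that $\oH(X'_a)$ is killed by $(u_2-a)^n$ but not by $(u_2-a)^j$. The module $X'_a$ determines $a$. Lemma \ref{LemBound} gives $e(X'_a)\ge\mu(X'_a)>b$, while Lemma \ref{LemCurve} (2) bounds $e(X'_a)$ independently of $a$. So $|k|$ of these modules share a multiplicity $m>b$.
\end{proof}

\section{Sparse rings}\label{Section_Sparse}

The following notion allows us to handle finite and countable type together.

\begin{defn}
We call $R$ {\it sparse} if there is a set $\s$ of finitely generated $R$-modules, with $|\s|<\max(|k|,\aleph_0)$, such that $\CM_0(R)\subseteq\add\s$. Here $\add\s$ consists of the summands of finite direct sums of members of $\s$.
\end{defn}

A ring of finite CM type is sparse, and so is a ring of countable CM type with uncountable residue field. If $R$ is complete and $k$ is infinite, then by the Krull--Schmidt theorem $R$ is sparse exactly when $\CM_0(R)$ has fewer than $|k|$ indecomposables.

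\subsection{The multiplicity is minimal}

\begin{lem}\label{LemAscent}
If $R$ is sparse, then so is the completion $R'$ of its strict henselization.
\end{lem}
\begin{proof}
Let $N\in\CM_0(R')$. By Fact \ref{FactSplit}, up to free summands $N$ is a summand of $\Omega^dL$ for an $R'$-module $L$ of finite length. Suppose $\m^nL=0$. The ring $R'/\m^nR'$ is a filtered union of finite \'etale $R/\m^n$-algebras, so $L$ is extended from a finite module $L_0$ over one such algebra $D$. By separability $L_0$ is a summand of $D\otimes_RL_0$, and thus $L$ is a summand of $R'\otimes_RL_0$. Since $\Omega_R^dL_0\in\CM_0(R)\subseteq\add\s$, we obtain $N\in\add(R'\otimes_R\s)$.
\end{proof}

\begin{cor}\label{CorMin}
A sparse ring of dimension at least two has minimal multiplicity.
\end{cor}
\begin{proof}
The ring $R'$ has the same dimension, embedding dimension and multiplicity as $R$. Apply Lemma \ref{LemAscent} and Theorem \ref{ThmBT}.
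\end{proof}

\begin{cor}\label{CorGor}
A Gorenstein local ring of countable CM type with uncountable residue field is a hypersurface.
\end{cor}
\begin{proof}
For $d\ge2$, use Corollary \ref{CorMin} and Fact \ref{FactMin}. The remaining cases are classical, and we recall them. Suppose $\edim R\ge d+2$. If $d=0$, the modules $R/I$ with $\m^2\subseteq I\subseteq\m$ form an uncountable family.

For $d=1$ we follow \cite{Da}. Let $(x)$ be a reduction of $\m$. The Gorenstein ring $R/xR$ has length $e\ge4$. Put $B=R[\m/x]$ and $D=B/xB$, so that $\dim_kD=e$. The preimage in $B$ of a plane in $D$ containing a unit is an MCM module which generates $B$ over $B$. Any isomorphism between two of these modules is therefore multiplication by a unit of $B$. The orbits of $D^\times/k^\times$ have dimension at most $e-1$, while the Grassmannian of planes has dimension $2e-4>e-1$. So there are uncountably many orbits.
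\end{proof}

\subsection{The blow-up is sparse}

Let $Y\to\Spec R$ be the blow-up of $\m$. Its exceptional divisor is $E=\Proj G$, where $G=\gr_\m R$. If $k$ is infinite, $Y$ is covered by the charts $\Spec A$ of section \ref{Section_Syzygy}, as $x$ runs through the members of a minimal reduction.

\begin{lem}\label{LemExact}
Let $k$ be infinite and let $R$ have minimal multiplicity. Let $M$ be an $A$-module, finitely generated over $R$, on which $x$ is regular. If $F$ is its minimal free resolution over $R$, then $\wt F$ is a free resolution of $M$ over $A$.
\end{lem}
\begin{proof}
We have $\m^iM=x^iM$. So the initial form $x^*$ is regular on $\gr_\m M$, and the quotient is a direct sum of copies of $k$ in degree zero. Thus $\Tor^G_i(\gr_\m M,k)$ embeds in a sum of copies of $\Tor_i^G(k,k)$. As $G$ is Koszul, $\gr_\m M$ has a linear resolution, which is $\lin F$ by Fact \ref{FactLin}.

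Inverting $x^*$ and taking degree zero, we see that the augmented complex $\wt F\to M$ is exact modulo $x$. Since $x$ is regular on its terms, $x$ acts bijectively on its homology. The complex is also exact after inverting $x$, because $A_x=R_x$. Hence it is exact.
\end{proof}

\begin{thm}\label{ThmBlowup}
Let $R$ be complete and sparse, with $d\ge2$ and $k$ algebraically closed.
\begin{enumerate}
\item For every closed point $p\in E$, the ring $\widehat\OO_{Y,p}$ is Cohen--Macaulay of dimension $d$, and is sparse.
\item The singular locus of $Y$ meets $E$ in finitely many closed points.
\end{enumerate}
\end{thm}
\begin{proof}
By Corollary \ref{CorMin} and Fact \ref{FactMin}, $E$ is Cohen--Macaulay. Hence so is $S=\widehat\OO_{Y,p}$. Choose a chart $\Spec A$ containing $p$, and a set $\s$ showing that $R$ is sparse. Put $\wt\s=\{\wt U\mid U\in\s\}$.

Let $0\ne N\in\CM_0(S)$. Choose a system of parameters $x,f_2,\dots,f_d$ of $S$ with the $f_i$ in a high power of the maximal ideal, and put $M=N/(f_2,\dots,f_d)N$. Then $x$ is regular on $M$, the module $M$ is $\m$-adically separated, and $M/\m M=M/xM$ is finite-dimensional over $k$. Since $R$ is complete, $M$ is finitely generated over $R$, and hence over $A$. Its support in $\Spec A$ consists of generizations of $p$, and $M\otimes_AS\cong M$.

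On the punctured spectrum of $S$, the module $M$ has projective dimension at most $c$. By faithfully flat descent, the same holds at every point of $\Spec A$ other than $p$. In particular it holds on $\Spec R_x$, so $X=\Omega^c_RM$ belongs to $\CM_0(R)$. Therefore $\wt X\in\add\wt\s$. By Lemma \ref{LemExact}, $\wt X$ is a $c$-th syzygy of $M$ over $A$. Thus it is locally free away from $p$, and by Fact \ref{FactSplit} the module $N$ is a summand of $\wt X\otimes_AS$, up to free summands. This proves (1).

If $p$ is singular, take $N=\Omega^d_Sk$, which is not free. Then $\uHom_A(\wt X,\wt X)$ has support $\{p\}$. So $p$ is an associated prime of $\uHom_A(\wt U,\wt U')$ for some $U,U'\in\s$. There are fewer than $|k|$ such primes in each of our $d$ charts. The singular locus of the excellent scheme $Y$ is closed, and a closed subset of $E$ of positive dimension has $|k|$ closed points. This proves (2).
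\end{proof}

\section{Rings of dimension at least four}\label{Section_High}

Fix $d\ge4$. Let $\mathcal R$ be the class of complete sparse rings of dimension $d$, with algebraically closed residue field, which satisfy the following condition.
\begin{itemize}
\item[$(\ast)$] The ring is regular in codimension at most three, and Gorenstein on the punctured spectrum.
\end{itemize}
These rings are normal domains of minimal multiplicity. If $R\in\mathcal R$, then $\widehat\OO_{Y,p}\in\mathcal R$ for every closed point $p\in E$. Indeed, $Y\setminus E$ is the punctured spectrum of $R$, the non-closed points of $E$ are regular on $Y$ by Theorem \ref{ThmBlowup}, and $(\ast)$ passes to the completion by excellence.

\subsection{Reduction to hypersurface singularities}

The next argument is a form of N\'eron's smoothening along an arc.

\begin{prop}\label{PropReduce}
If $\mathcal R$ contains a ring of multiplicity at least three, then it contains such a ring for which $\OO_{Y,p}$ is a hypersurface at every closed point $p\in E$.
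\end{prop}
\begin{proof}
Let $e$ be the least multiplicity $\ge3$ occurring in $\mathcal R$, and let $R\in\mathcal R$ have multiplicity $e$. Put $v=\edim R=d+e-1$, so that $E\subseteq\PP^{v-1}$. Since $\edim\OO_{Y,p}\le v$, the multiplicity of $\OO_{Y,p}$ is either $e$ or at most two. In the first case we call $p$ {\it bad}.

Call a closed point $p$ a {\it vertex} of $E$ if $\edim\OO_{E,p}=v-1$. Every bad point is a vertex. Every vertex is singular on $Y$, as $v-1>d$, so there are only finitely many vertices. The ideal of $E$ is generated by quadrics, and these are all singular at a vertex $p$. Thus, if $p$ lies in the chart of $x$, we have
\[ G\cong G'[x^*],\qquad \gr(\OO_{Y,p}/(x))\cong G',\qquad\text{where } G'=G/(x^*). \]

Suppose that the proposition is false. Then there is an infinite sequence
\[ R=O_0\subseteq O_1\subseteq O_2\subseteq\cdots \]
in which $O_{i+1}$ is the local ring at a bad point $p_i$ of the blow-up of $O_i$. Choose $x$ such that $p_0$ lies in its chart.

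We claim that $p_1$ also lies in the chart of $x$. Let $\mathfrak n$ be the maximal ideal of $O_1$. For all $j$ we have
\[ \ell(O_1/(\mathfrak n^{j+1},x))=\ell(\mathfrak n^j/\mathfrak n^{j+1})+\ell((\mathfrak n^{j+1}:x)/\mathfrak n^j). \]
By Fact \ref{FactMin}, $\gr O_1$ has the same Hilbert series as $G=G'[x^*]$, so the last term vanishes. Hence the initial form of $x$ is a regular linear form on $\gr O_1$, with quotient $G'$. If it vanished at $p_1$, then $p_1$ would be a vertex of $\Proj G'$, and $E=\Proj G'[x^*]$ would have a whole line of vertices. This proves the claim. By induction, the maximal ideal of $O_i$ generates $xO_{i+1}$ for every $i$.

The union of the $O_i$ is therefore a local domain with maximal ideal $(x)$ and residue field $k$. Its $x$-adic completion $V$ is a discrete valuation ring, and $R\to V$ is surjective since $R$ is complete. Let $P_i$ be the kernel of $O_i\to V$, and put $P=P_0$. The maximal ideal of $O_i$ is $(x)+P_i$. So $O_{i+1}$ is a localization of $O_i[P_i/x]$, and inductively $P_i=x^{-i}PO_i$.

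The $V$-module $P/P^2$ has rank $a=\edim R_P$. Choose generators $f_1,\dots,f_a$, $g_1,\dots,g_b$ of $P$, and $s\ge0$, with $x^sg_l\in P^2$ for all $l$. Then $x^{-s}g_l\in P_s^2$, so $P_s$ is generated by $a$ elements. This gives $v=\edim O_s\le a+1$. Since $\dim R_P=d-1$ and $R/P$ is regular, the inequalities of Nagata and Abhyankar yield
\[ e\ge e(R_P)\ge a-(d-1)+1\ge e. \]
Thus $R_P$ has minimal multiplicity $e\ge3$. It is not Gorenstein, contrary to $(\ast)$.
\end{proof}

\subsection{The exceptional divisor is a scroll}

\begin{prop}\label{PropScroll}
Let $R\in\mathcal R$ have multiplicity $e\ge3$, and suppose that $\OO_{Y,p}$ is a hypersurface at every closed point $p\in E$. Then $E$ is a smooth rational normal scroll.
\end{prop}
\begin{proof}
A local complete intersection which is regular in codimension at most three is factorial \cite[XI, Corollaire 3.14]{SGA}. So $Y$ is locally factorial, and $E=\sum m_iE_i$ with prime Cartier divisors $E_i$. Since $\OO_Y(-E)|_E=\OO_E(1)$, every line $L\subseteq E$ satisfies
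\begin{equation}\label{EqLine}
\sum m_i\,(E_i\cdot L)=-1.
\end{equation}
The scheme $E$ is connected and $2$-regular, so Fact \ref{FactSmall} applies. The $E_i$ have dimension $c\ge3$.

For $j\ne i$, the restriction $E_j|_{E_i}$ is an effective Cartier divisor supported on a linear space, and we claim that it is nef. If $E_i$ is a smooth scroll, a linear space of dimension $c-1\ge2$ in it is a fibre of $E_i\to\PP^1$, and the claim is clear. Otherwise $E_i$ is a linear space, a smooth quadric of dimension at least three, or a cone. Its Picard group is then generated by $\OO(1)$, so every effective Cartier divisor is nef.

If $E$ is reducible, two components $E_1,E_2$ meet, necessarily in a linear space of dimension $c-1$. Take a line $L$ in it. Each number $E_j\cdot L$ can be computed on one of $E_1,E_2$ different from $E_j$, and so is nonnegative. This contradicts (\ref{EqLine}). Hence $E=m_1E_1$. As $E_1$ contains a line, (\ref{EqLine}) gives $m_1=1$.

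So $E$ is a Gorenstein variety of minimal degree $e\ge3$. It is not a cone, since the local ring at a vertex would have minimal multiplicity $e$ and would not be Gorenstein. By Fact \ref{FactSmall} it is a smooth scroll.
\end{proof}

It is well known that the graded cones over these scrolls carry families of MCM modules; see \cite{AR,FP}. We transfer such a family to $R$ by lifting bundles from the exceptional divisor, as Kahn \cite{Ka} did for surface singularities.

\begin{prop}\label{PropLift}
Let $R$ be a complete domain of minimal multiplicity, with $k$ algebraically closed. If $E$ is a smooth rational normal scroll of dimension $c\ge3$, then $R$ is not sparse.
\end{prop}
\begin{proof}
Write $E=\PP(\bigoplus_{i=1}^c\OO_{\PP^1}(a_i))$ with $a_i\ge1$ and $\sum a_i=e$. Let $h$ and $f$ be the classes of a hyperplane and of a fibre. The canonical class is $-ch+(e-2)f$. Put
\[ \mathcal L_1=\OO_E(h-f),\qquad \mathcal L_2=\OO_E((e-1)f). \]
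By projection to $\PP^1$ and Serre duality, $\mathcal L_i(-j)$ has no cohomology for $1\le j\le c$. The same then holds for any extension
\[ 0\to\mathcal L_1\to\V_0\to\mathcal L_2\to0, \]
so $\V_0$ is an Ulrich bundle. By \cite[Proposition 2.1]{ES}, $W=\bigoplus_{j\ge0}\mathrm H^0(\V_0(j))$ is an MCM $G$-module generated in degree zero, and $\mathrm H^1(\V_0(j))=0$ for all $j$.

The space $\Ext^1(\mathcal L_2,\mathcal L_1)=\bigoplus_i\mathrm H^1(\PP^1,\OO(a_i-e))$ has dimension $(c-1)e-c\ge3$. As $\Hom(\mathcal L_1,\mathcal L_2)=0$, non-proportional classes give non-isomorphic bundles. We thus have $|k|$ different bundles $\V_0$.

Let $\mathcal I=\m\OO_Y$. The obstructions to lifting $\V_0$ to the successive thickenings of $E$ lie in $\mathrm H^2(E,\mathcal End(\V_0)(j))$ for $j\ge1$. These groups vanish, since $\mathcal End(\V_0)(j)$ is filtered by line bundles $\OO_E(\alpha h+\beta f)$ with $\alpha\ge0$, which have no higher direct images on $\PP^1$. By Grothendieck's existence theorem, $\V_0$ extends to a vector bundle $\V$ on $Y$.

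Put $N_j=\mathrm H^0(Y,\mathcal I^j\V)$ and $N=N_0$. Serre vanishing and descending induction give $\mathrm H^1(Y,\mathcal I^j\V)=0$ for $j\ge0$. Hence $\bigoplus_jN_j/N_{j+1}=W$. This filtration of $N$ is $\m$-stable and $W$ is generated in degree zero, so $N_j=\m^jN$ and $\gr_\m N=W$. Consequently $N$ is a module of rank two in $\CM_0(R)$, and it determines $\V_0$. We have found $|k|$ such modules, each with at most two indecomposable summands. So $R$ is not sparse.
\end{proof}

\subsection{Classification}

\begin{thm}\label{ThmHigh}
Let $R$ be an excellent sparse ring of dimension $d\ge4$ with perfect residue field. If $R$ satisfies $(\ast)$, then $R$ is a hypersurface of multiplicity at most two.
\end{thm}
\begin{proof}
The map $R\to R'$ of Lemma \ref{LemAscent} is regular, and its closed fibre is the algebraic closure of $k$. So $R'\in\mathcal R$. By Propositions \ref{PropReduce}, \ref{PropScroll} and \ref{PropLift}, every ring in $\mathcal R$ has multiplicity at most two.
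\end{proof}

\begin{cor}\label{CorHigh}
An excellent Cohen--Macaulay local ring $R$ with perfect residue field $k$ is a hypersurface in each of the following cases.
\begin{enumerate}
\item $d\ge4$, and $R$ has finite CM type.
\item $d\ge4$, $k$ is uncountable, and $R$ is an isolated singularity of countable CM type.
\item $d\ge5$, $k$ is uncountable of characteristic zero, and $R$ has countable CM type.
\end{enumerate}
\end{cor}
\begin{proof}
A ring of finite CM type is an isolated singularity \cite[Chapter 7]{LW}. So (1) and (2) are cases of Theorem \ref{ThmHigh}.

In case (3), the singular locus has dimension at most one by \cite{HL}. To verify $(\ast)$, it remains to show that $R_P$ is Gorenstein when $\dim R/P=1$. Any $R_P$-module $L\ne0$ of finite length is the localization of a finitely generated $R$-submodule $L_0\subseteq L$. This has depth one, so $\Omega^{d-1}_RL_0$ is MCM. By Fact \ref{FactSplit}, every module in $\CM_0(R_P)$ is therefore a summand of the localization of an MCM $R$-module. The residue field of $R_P$ is uncountable and perfect. Thus $R_P$ is a sparse isolated singularity of dimension at least four, and is a hypersurface by Theorem \ref{ThmHigh}. The same theorem now applies to $R$.
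\end{proof}

\begin{cor}\label{CorC}
Let $R$ be a complete Cohen--Macaulay local ring with residue field $\mathbb C$, which is not regular.
\begin{enumerate}
\item Suppose that $d\ge5$, or that $R$ is Gorenstein with $d\ge1$. Then $R$ has countable CM type if and only if it is a hypersurface of type $A_n$, $D_n$, $E_6$, $E_7$, $E_8$, $A_\infty$ or $D_\infty$.
\item Suppose that $R$ is an isolated singularity, and that $d\ge4$ or $R$ is Gorenstein with $d\ge1$. Then either $R$ is a simple hypersurface singularity and has finite CM type, or for infinitely many $m$ there are uncountably many indecomposable MCM modules of multiplicity $m$.
\end{enumerate}
\end{cor}
\begin{proof}
By \cite{Kn,BGS}, the singular complete hypersurfaces over $\mathbb C$ of positive dimension and countable CM type are those listed in (1). The isolated singularities among them are the simple ones, and these have finite CM type. Together with Corollaries \ref{CorGor} and \ref{CorHigh}, this proves (1). It also shows that a ring as in (2) which is not simple has uncountably many indecomposable MCM modules.

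For such a ring we argue as Smal{\o} \cite{Sm} did for artin algebras. The Auslander--Reiten quiver of $R$ is locally finite \cite[Theorem 5.9]{Yo}, so it has uncountably many components. By \cite[Theorem 6.2]{Yo}, a component on which the multiplicity is bounded would be finite and equal to the whole quiver. Hence, for every $b$, each component contains a module of multiplicity greater than $b$. Uncountably many of these have the same multiplicity.
\end{proof}

\begin{thebibliography}{EGHP}

\bibitem[AR]{AR} M. Auslander, I. Reiten, {\it The Cohen--Macaulay type of Cohen--Macaulay rings}, Adv. Math. 73 (1989).

\bibitem[BGS]{BGS} R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, {\it Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987).

\bibitem[Da]{Da} E. C. Dade, {\it Some indecomposable group representations}, Ann. of Math. 77 (1963).

\bibitem[Di]{Di} E. Dieterich, {\it Reduction of isolated singularities}, Comment. Math. Helv. 62 (1987).

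\bibitem[EGHP]{EGHP} D. Eisenbud, M. Green, K. Hulek, S. Popescu, {\it Small schemes and varieties of minimal degree}, Amer. J. Math. 128 (2006).

\bibitem[EHa]{EHa} D. Eisenbud, J. Harris, {\it On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. 46, Part 1 (1987).

\bibitem[EHe]{EHe} D. Eisenbud, J. Herzog, {\it The classification of homogeneous Cohen--Macaulay rings of finite representation type}, Math. Ann. 280 (1988).

\bibitem[ES]{ES} D. Eisenbud, F.-O. Schreyer, {\it Resultants and Chow forms via exterior syzygies}, J. Amer. Math. Soc. 16 (2003).

\bibitem[FP]{FP} D. Faenzi, J. Pons-Llopis, {\it The Cohen--Macaulay representation type of projective arithmetically Cohen--Macaulay varieties}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).

\bibitem[He]{He} J. Herzog, {\it Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen--Macaulay-Moduln}, Math. Ann. 233 (1978).

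\bibitem[HI]{HI} J. Herzog, S. Iyengar, {\it Koszul modules}, J. Pure Appl. Algebra 201 (2005).

\bibitem[HL]{HL} C. Huneke, G. J. Leuschke, {\it Local rings of countable Cohen--Macaulay type}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[Ka]{Ka} C. P. Kahn, {\it Reflexive modules on minimally elliptic singularities}, Math. Ann. 285 (1989).

\bibitem[Kn]{Kn} H. Kn\"orrer, {\it Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[LN]{LN} Y. Liu, H. Nakaoka, {\it Hearts of twin cotorsion pairs on extriangulated categories}, J. Algebra 528 (2019).

\bibitem[LW]{LW} G. J. Leuschke, R. Wiegand, {\it Cohen--Macaulay representations}, Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem[Sa]{Sa} J. D. Sally, {\it On the associated graded ring of a local Cohen--Macaulay ring}, J. Math. Kyoto Univ. 17 (1977).

\bibitem[Sc]{Sc} F.-O. Schreyer, {\it Finite and countable CM-representation type}, Lecture Notes in Math. 1273, Springer, 1987.

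\bibitem[SGA]{SGA} A. Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem[Sm]{Sm} S. O. Smal{\o}, {\it The inductive step of the second Brauer--Thrall conjecture}, Canad. J. Math. 32 (1980).

\bibitem[St]{St} B. Stone, {\it Super-stretched and graded countable Cohen--Macaulay type}, J. Algebra (2014).

\bibitem[Ta]{Ta} R. Takahashi, {\it Classifying thick subcategories of the stable category of Cohen--Macaulay modules}, Adv. Math. 225 (2010).

\bibitem[Yo]{Y
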